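\documentclass[11pt,reqno]{article}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def \proof {\noindent {\bf Proof.}\ \ }
\def \remarks {\noindent {\bf Remarks.}\ \ }
\def \endproof {{\mbox{}\nolinebreak\hfill\rule{2mm}{2mm}\par\medbreak}}

\def \R {\mathbb{R}}
\def \P {\mathbb{P}}
\def \E {\mathbb{E}}
\def \OO {\mathcal{O}}
\def \KK {\mathcal{K}}
\def \LL {\mathcal{L}}
\def \e {\varepsilon}
\def \d {\delta}
\def \s {\sigma}
\def \diam {{\rm diam}}
\def \tr {{\rm tr}}
\newcommand{\ip}[2]{\langle #1, #2 \rangle}

\begin{document}
\title{On random intersections of arbitrary sets \\
{\normalsize With a proof of the isoperimetry of waists in all dimensions}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

Vershynin \cite{V} and Rudelson and Vershynin \cite{RV} bound the diameter
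of $K \cap UL$, for symmetric convex bodies $K, L$ in $\R^n$ and a random
$U \in \OO(n)$, using one section of each body. Their argument has two steps.
The first is Gromov's isoperimetry of waists, which says that among the
images of odd continuous maps $S^k \to S^{n-1}$ the equator has the smallest
neighborhoods. Gromov \cite[6.3.B]{G} proved this when $n$ is even and $n-k$
is a power of two. The general case is stated as a conjecture in \cite{V},
where a weaker estimate is used in its place. The second step is a net
argument, which passes from measures of neighborhoods to a random rotation
and loses both in the dimensions and in the diameter.

We prove sharp inequalities for both steps, valid for arbitrary closed
subsets of the sphere. The first settles the conjecture, with the cases of
equality, and is an exact form of Gordon's escape theorem. The second is a
Chevet--Gordon inequality for Haar distributed orthogonal matrices.

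Throughout, $n \ge 2$, $D$ is the unit Euclidean ball, and $\s$ and $d$ are
the uniform probability measure and the geodesic distance on $S^{n-1}$. We
write $X_\theta$ for the closed $\theta$-neighborhood of $X$, and $S^k$ for a
great sphere of dimension $k$. Also $h_X(y) = \max_{x \in X} \ip{x}{y}$.
The vectors $u, v, e$ are independent and uniform on $S^{n-1}$, and $C, c$
are positive absolute constants.

\begin{theorem}                     \label{subspace}
  Let $X \subset S^{n-1}$ be closed and symmetric, and let $F$ be a uniformly
  distributed subspace of $\R^n$ of codimension $k$, $0 \le k \le n-1$.
  Then for every $0 < \theta < \pi/2$
  $$
  \P \{ X \cap F \ne \emptyset \}
  \le \frac{\s(X_\theta)}{\s((S^k)_\theta)}.
  $$
  Without the symmetry assumption, the same holds with $S^k$ replaced by a
  closed hemisphere of $S^k$.
\end{theorem}

Equality holds for $X = S^k$, and in the second statement for a hemisphere.

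\begin{corollary}[Isoperimetry of waists]     \label{waist}
  Let $1 \le k \le n-1$, and let $X \subset S^{n-1}$ be a closed symmetric
  set that meets every subspace of codimension $k$. In particular, $X$ may be
  the image of any odd continuous map $S^k \to S^{n-1}$. Then
  $$
  \s(X_\theta) \ge \s((S^k)_\theta)
  \ \ \ \text{for all } 0 < \theta < \pi/2.
  $$
  If equality holds for one such $\theta$, then $X$ is a great $k$-sphere.
\end{corollary}

\remarks
{\bf 1.} Besides Gromov's cases, the inequality was known for zero sets of odd
maps $S^{n-1} \to \R^{n-1-k}$ (Pali\'c \cite{P}, Akopyan and Karasev
\cite{AK}) and for minimal submanifolds \cite{AK}. The proofs for zero sets
use equivariant partitions of the sphere into convex pieces.
Corollary \ref{waist} has no topological hypothesis. It covers those zero sets,
and also the lift of every $k$-cycle in $\R P^{n-1}$ that is not homologous
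to zero mod $2$. For smooth $k$-dimensional $X$, the limit $\theta \to 0$ of
Theorem \ref{subspace} is the bound given by Crofton's formula.

{\bf 2.} Take for $\theta$ the median of $d(u,S^k)$ and estimate
$\s(X_\theta)$ by concentration. This gives back the phenomenon of Gordon
\cite{Go2}: $F$ is likely to miss $X$ once $\sqrt{k}$ is well above the
Gaussian width of $X$. Theorem \ref{subspace} also puts Milman's passage from
large sets to subspaces \cite{M} in exact form. For $1 \le m \le n-1$,
\begin{quote}
  if $A$ is symmetric and $\s(A) > \s((S^{m-1})_{\pi/2-\theta})$,
  then $A_\theta$ contains a great $m$-sphere.
\end{quote}
To see this, apply the theorem to $X = \{x : d(x,A) \ge \theta\}$, with
$k = n-1-m$ and an angle slightly smaller than $\theta$. Thinner tubes around
$S^{m-1}$ show that the threshold cannot be lowered.

{\bf 3.} Let $K$ be a symmetric convex body, and let $c_k > 0$ be the least
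radius of its sections of codimension $k-1$ (the Gelfand number). Let $g$ and
$g_k$ be standard Gaussian vectors in $\R^n$ and $\R^k$.
Theorem \ref{subspace} for $X = c_k^{-1} K \cap S^{n-1}$ gives
$$
\P \{ h_K(g) \le t \} \le \P \{ c_k |g_k| \le t \}
\ \ \ \text{for all } t > 0.
$$
Thus the $k$-dimensional ball is extremal in the low $M^*$-estimate at every
quantile. In particular $c_k \le \E h_K(g) / \E|g_k|$. This last bound is in
\cite{PT} up to a constant, and in \cite{Go2} with $g_{k-1}$ in place of $g_k$.

\medskip

In the second theorem both sets are arbitrary. Here $d(X,Y)$ is the least
distance between a point of $X$ and a point of $Y$.

\begin{theorem}                     \label{two sets}
  Let $X, Y \subset S^{n-1}$ be closed and nonempty, and let $U \in \OO(n)$
  be Haar distributed. Put $\kappa = 1$ if both sets are symmetric, and
  $\kappa = 2$ otherwise. Then for all $s \ge 0$ and $0 < \theta < \pi$
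  $$
  \P \{ d(X,UY) \le s \} \cdot \P \{ d(u,v) \le \theta \}
  \le \kappa \, \P \{ d(u,X) + d(v,Y) \le s + \theta \}.
  $$
  In particular,
  \begin{equation}                  \label{meet}
  \P \{ X \cap UY \ne \emptyset \}
  \le 2 \kappa \, \P \{ d(u,X) + d(v,Y) \le \pi/2 \}.
  \end{equation}
\end{theorem}

Put $\d(X) = n \, \E (h_X(u)_+)^2$, so that $\d(S^{k-1}) = k$, and put
$M^*(K) = \E h_K(u)$.

\begin{corollary}                   \label{bodies}
  Let $0 < \e < 1$.

  (i) If closed nonempty sets $X, Y \subset S^{n-1}$ satisfy
  $\d(X) + \d(Y) \le (1-\e) n$, then
  $\P \{ X \cap UY \ne \emptyset \} \le 4 e^{-\e^2 (n-1)/8}$.

  (ii) If $K$ and $L$ are convex bodies containing the origin, then with
  probability at least $1 - 8 e^{-\e^2 (n-1)/4}$
  $$
  K \cap UL \subseteq \frac{\sqrt{M^*(K)^2 + M^*(L)^2}}{1-\e} \; D.
  $$

  (iii) Let $K$ and $L$ be symmetric convex bodies with sections of
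  dimensions $k$ and $l$, $k + l > n$, both of diameter at most $1$. Put
  $\psi = \arcsin \sqrt{k/n} + \arcsin \sqrt{l/n} - \pi/2$. If $\e < \psi$, then
  $$
  \P \Big\{ \diam(K \cap UL) > \frac{1}{\sin((\psi - \e)/2)} \Big\}
  \le C e^{-c \e^2 n}.
  $$
\end{corollary}

\remarks
{\bf 1.} The inequality of Chevet and Gordon \cite{C, Go1} compares
$\max \ip{x}{Gy}$, for a Gaussian matrix $G$, with $h_X(g) + h_Y(g')$.
Theorem \ref{two sets} has the same shape, with angles in place of inner
products. The usual comparison of $U$ with $G$ gives statements like (i) and
(ii) only up to constant factors. The factor $2$ in \eqref{meet} for symmetric
sets cannot be lowered: take the unit spheres of two subspaces whose dimensions
tend to infinity and add up to $n+1$.

{\bf 2.} When $X$ generates a convex cone, $\d(X)$ is the statistical
dimension of that cone. For two convex cones, a bound of the form (i) is one
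half of the phase transition of Amelunxen, Lotz, McCoy and Tropp \cite{ALMT}.
Their proof uses the conic kinematic formula, which needs convexity. Two
subspaces with dimensions adding up to $n+1$ show that the threshold in (i)
is sharp. Their unit balls, slightly thickened, do the same for (ii).

{\bf 3.} In the setting of \cite{RV} we have $l = n - ak$, so that
$\psi \ge (1 - \sqrt{a}) \sqrt{k/n}$. Thus (iii) replaces the bound
$C (n/k)^2$ for $a < 0.03$ by $C (1-\sqrt a)^{-1} \sqrt{n/k}$ for all $a < 1$,
with probability at least $1 - C e^{-c (1-\sqrt a)^2 k}$. See
\cite{GMT, LPT, GLTV} for other bounds of this type. Part (iii) also identifies
the extremal bodies. For long cylinders over balls of dimensions $k$ and $l$,
the diameter is at least $1/\sin(\psi'/2)$, where $\psi'$ is the least angle
between their axes. If $k/n$ and $l/n$ converge to limits in $(0,1)$, then
$\psi' \le \psi + o(1)$ in probability by Wachter's theorem \cite{W}. So in
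this regime even the constant in (iii) is asymptotically exact.

\medskip

Theorem \ref{subspace} comes from an identity in law for one random
hyperplane. When $X$ generates a convex cone, the identity follows from the
spherical Steiner and Crofton formulas (see \cite{MT}). The point is that it
holds for every $X$. We derive it from a classical planar formula that counts
tangent lines (see \cite{S}).

\begin{lemma}                       \label{identity}
  Let $X \subset S^{n-1}$ be closed and nonempty. Let $T$ be the convex hull
  of $X \cup \{0\}$, and put $h = h_T$ and
  $m(y,y') = \max \{ \ip{x}{y} : x \in T, \ \ip{x}{y'} = 0 \}$.
  Then for every Borel set $I \subset \R$
  $$
  \P \{ h(u)^2 \in I, \ h(u) > 0 \}
  = \P \{ m(u,e)^2 + \ip{u}{e}^2 \in I, \ h(e) > 0 \}.
  $$
\end{lemma}

\proof
At almost every $y \in \R^n$ the function $h$ is differentiable. Then
$\nabla h(y)$ is the unique maximizer of $\ip{\cdot}{y}$ on $T$, so it is an
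extreme point of $T$. Hence for almost every $y$
\begin{equation}                    \label{gradient}
\begin{aligned}
  h(y) > 0 &\ \Longrightarrow \ |\nabla h(y)| = 1, \\
  h(y) = 0 &\ \Longrightarrow \ \nabla h(y) = 0
     \ \text{ and } \ T \cap y^\perp = \{0\}.
\end{aligned}
\end{equation}

Write $u = g/|g|$ and $e = g'/|g'|$, where $g, g'$ are independent standard
Gaussian vectors. Consider the planar convex set
$$
Q = \{ (\ip{x}{g}, \ip{x}{g'}) : x \in T \},
$$
which contains the origin. Put $g_\varphi = g \cos\varphi + g' \sin\varphi$ and
$g'_\varphi = -g \sin\varphi + g' \cos\varphi$. This pair has the law of
$(g,g')$. In the direction $\nu_\varphi = (\cos\varphi, \sin\varphi)$, the
support function of $Q$ is $H(\varphi) = h(g_\varphi)$ and its radial
function is $r(\varphi) = m(g_\varphi, g'_\varphi)$.

The map $(\varphi,w) \mapsto H(\varphi) \nu_\varphi + w \nu_{\varphi+\pi/2}$
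on $[0,2\pi) \times \R$ parametrizes the supporting lines of $Q$. It is locally
Lipschitz, with Jacobian $|w - H'(\varphi)|$. Points outside $Q$ have exactly
two preimages, and interior points of $Q$ have none. By the area formula,
for $\lambda > 0$,
\begin{equation}                    \label{tangents}
\int_0^{2\pi} \!\! \int_\R e^{-\lambda (H^2 + w^2)} |w - H'| \, dw \, d\varphi
= 2 \int_{\R^2 \setminus Q} e^{-\lambda |p|^2} dp
= \frac{1}{\lambda} \int_0^{2\pi} e^{-\lambda r^2} d\varphi.
\end{equation}

We take expectations. By \eqref{gradient}, conditionally on $g_\varphi$ the
variable $H'(\varphi) = \ip{\nabla h(g_\varphi)}{g'_\varphi}$ is standard
normal if $H(\varphi) > 0$, and is zero otherwise. For a standard normal $z$,
$$
\int_\R e^{-\lambda w^2} \E |w - z| \, dw = \frac{\sqrt{1+2\lambda}}{\lambda},
\qquad
\int_\R e^{-\lambda w^2} |w| \, dw = \frac{1}{\lambda}.
$$
So \eqref{tangents} yields
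$$
\sqrt{1 + 2\lambda} \ \E \big[ e^{-\lambda h(g)^2} ; \, h(g) > 0 \big]
+ \P \{ h(g) = 0 \} = \E \, e^{-\lambda m(g,g')^2}.
$$
By \eqref{gradient}, $m(g,g') = 0$ almost surely on the event $h(g') = 0$.
The contribution of this event therefore cancels the second term on the left.
Next, $z = \ip{g}{e}$ is standard normal and independent of the pair
$(g', m(g,g'))$, and $\E e^{-\lambda z^2} = (1+2\lambda)^{-1/2}$. Hence
$$
\E \big[ e^{-\lambda |g|^2 h(u)^2} ; \, h(u) > 0 \big]
= \E \big[ e^{-\lambda |g|^2 (m(u,e)^2 + \ip{u}{e}^2)} ; \, h(e) > 0 \big].
$$
Expand both sides in powers of $\lambda$ near zero. Since $|g|$ is independent
of $(u,e)$, the two measures in the statement have the same moments. Both are
supported in $[0,1]$, so they coincide.
\endproof

\noindent {\bf Proof of Theorem \ref{subspace}. }
We may assume $X \ne \emptyset$. For a subspace $E$ put
$$
\Delta(E) = |P_E u|^2 - \max_{x \in X \cap E} (\ip{x}{u}_+)^2,
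$$
with $\Delta(E) = +\infty$ if $X \cap E = \emptyset$. We claim that
\begin{equation}                    \label{one step}
\P \{ \Delta(\R^n) \le t \} \ge \P \{ \Delta(e^\perp) \le t \}
\ \ \ \text{for all } t \ge 0.
\end{equation}
For $t \ge 1$ the left side equals $1$. For $t < 1$, Lemma \ref{identity}
shows that it equals
$$
\P \{ |P_{e^\perp} u|^2 - m(u,e)^2 \le t, \ h(e) > 0 \}.
$$
On the event $X \cap e^\perp \ne \emptyset$ we have $h(e) > 0$ almost surely,
by \eqref{gradient}. Also $m(u,e) \ge \ip{x}{u}_+$ for all
$x \in X \cap e^\perp$. This proves \eqref{one step}. The inequality is
trivially true for the empty set as well.

Let $\R^n = F_0 \supset F_1 \supset \cdots \supset F_k = F$ be a uniform random
flag, independent of $u$. Given $F_j$ and $|P_{F_j} u|$, the direction of
$P_{F_j} u$ is uniform in $F_j$, and $F_{j+1}$ is an independent uniform
hyperplane of $F_j$. Apply \eqref{one step} inside $F_j$, to the set
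$X \cap F_j$ and the level $t / |P_{F_j} u|^2$. We get
$\P \{ \Delta(F_j) \le t \} \ge \P \{ \Delta(F_{j+1}) \le t \}$. Therefore
$$
\s(X_\theta) = \P \{ \Delta(\R^n) \le \sin^2\theta \}
\ge \P \{ \Delta(F) \le \sin^2\theta \}.
$$
Now fix $F$ and suppose that it contains a point $x \in X$. Then $\Delta(F)$
is at most the squared Euclidean distance from $u$ to $F^\perp + \R_+ x$. If
$X$ is symmetric, it is at most the squared distance to $F^\perp + \R x$. These
two sets cut $S^{n-1}$ in a $k$-dimensional hemisphere and in a great
$k$-sphere. So, given such an $F$, the probability that
$\Delta(F) \le \sin^2\theta$ is at least the measure of the corresponding
$\theta$-neighborhood.
\endproof

\noindent {\bf Proof of Corollary \ref{waist}. }
Let $f : S^k \to S^{n-1}$ be odd and continuous, and let $F$ have codimension
$k$. By the Borsuk--Ulam theorem $P_{F^\perp} f$ has a zero, so $f(S^k)$ meets
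$F$. The inequality is thus a case of Theorem \ref{subspace}.

Assume that equality holds at $\theta$. If $k = n-1$, the hypothesis forces
$X = S^{n-1}$. So let $k \le n-2$. Put $b = |P_{e^\perp} u|^2$ and
$u' = P_{e^\perp} u / \sqrt{b}$. The variable $b$ is independent of $(u',e)$
and has a positive density on $(0,1)$. Since $X$ is symmetric, $h > 0$ almost
everywhere. By Lemma \ref{identity}, $\sin^2 d(u,X)$ has the law of
$b \, (1 - m(u',e)^2)$.

Let $G$ be the distribution function of $1 - m(u',e)^2$, and let $G_0$ be the
same function for the set $S^k$. We have
$1 - m(u',e)^2 \le \sin^2 d(u', X \cap e^\perp)$, with equality for $S^k$.
The set $X \cap e^\perp$ meets every subspace of codimension $k-1$ in
$e^\perp$. So Theorem \ref{subspace} gives $G \ge G_0$. Moreover, for all
$0 < \theta' < \pi/2$,
$$
\s(X_{\theta'}) - \s((S^k)_{\theta'}) = \E \, (G - G_0)(\sin^2\theta' / b).
$$
Equality at $\theta$ forces $G = G_0$ almost everywhere on
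$(\sin^2\theta, \infty)$. Hence equality holds for all
$\theta' \in (\theta, \pi/2)$. This means that
$\s \{ h_X < \e \} = \s \{ h_{S^k} < \e \}$ for small $\e$, and the right side
is of order $\e^{k+1}$.

Let $E$ be the span of $X$. The function $h_X(y)$ is equivalent to $|P_E y|$.
So $\s \{ h_X < \e \}$ is of order $\e^{\dim E}$ if $E \ne \R^n$, and vanishes
for small $\e$ otherwise. Thus $\dim E = k+1$. Finally, for every unit vector
$x \in E$ the set $X$ meets $E^\perp + \R x$, so $x \in X$.
\endproof

For Theorem \ref{two sets} we deform $X \times Y$ by a random flow. The flow
shrinks neighborhoods on average, and it ends by stretching the set along the
graph of an orthogonal operator.

Let $\Sigma = S^{n-1} \times S^{n-1}$, with the measure $\mu = \s \times \s$
and the metric
$$
\rho((u,v),(x,y)) = d(u,x) + d(v,y).
$$
We write $Z^\theta$ for the open $\theta$-neighborhood of $Z \subset \Sigma$.
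The group $\OO(n,n)$ of the quadratic form $|x|^2 - |y|^2$ acts on $\Sigma$:
apply the matrix, then divide by the common length of the two components.
Its subgroup $\KK = \OO(n) \times \OO(n)$ preserves $\rho$ and $\mu$. For an
$n \times n$ matrix $B$, put $\widehat{B}(x,y) = (By, B^T x)$. Let $B_t$ be a
matrix of independent standard Brownian motions. Define $A_t \in \OO(n,n)$ by
the Stratonovich equation
$$
dA_t = (\circ \, d\widehat{B}_t) \, A_t, \qquad A_0 = I.
$$

The proof of the next lemma follows the pattern of Slepian's comparison. The
product $(1-p)(1-q)$ in \eqref{sign} is the one familiar from the Gaussian
inequality \cite{C, Go1}.

\begin{lemma}                       \label{flow}
  For every $Z \subset \Sigma$, $0 < \theta < \pi$ and $t \ge 0$, we have
  $\E \, \mu((A_t Z)^\theta) \le \mu(Z^\theta)$.
\end{lemma}

\proof
By monotone convergence we may assume that $Z = \{ z_1, \ldots, z_N \}$.
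Let $E_{ab}$ be the matrix units, and let $V_{ab}$ be the vector field on
$\Sigma$ generated by $\widehat{E}_{ab}$. Let $R_c$ run over the fields
generated by the rotations $E_{ab} - E_{ba}$, $a < b$, in either factor. These
fields also act diagonally on $\Sigma^N$, and the process
$(A_t z_1, \ldots, A_t z_N)$ has generator $\frac12 \sum V_{ab}^2$. Put
$$
\LL = \sum V_{ab}^2 - \sum R_c^2,
$$
$$
\Gamma_f(z,z') = \sum V_{ab} f(z) \, V_{ab} f(z') - \sum R_c f(z) \, R_c f(z').
$$
Suppose that $f$ has gradient $(\xi,\eta)$ at $z = (x,y)$. Then the field
generated by $\widehat B$ differentiates $f$ to
$\ip{\xi}{By} + \ip{\eta}{B^T x}$. With primes for the data at $z'$, we obtain
\begin{equation}                    \label{Gamma}
\begin{aligned}
\Gamma_f(z,z') = {} &
\ip{\xi \otimes y + x \otimes \eta}{\ \xi' \otimes y' + x' \otimes \eta'} \\
& - \ip{x \wedge \xi}{x' \wedge \xi'} - \ip{y \wedge \eta}{y' \wedge \eta'}.
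\end{aligned}
\end{equation}
Since $\xi \perp x$ and $\eta \perp y$, we have $\Gamma_f(z,z) = 0$. So on a
single copy of $\Sigma$ the operator $\LL$ is a vector field. This field is
$\KK$-invariant, and each point is fixed by an element of $\KK$ that acts as
$-I$ on its tangent space. Hence $\LL = 0$ on $\Sigma$. It follows that on
$\Sigma^N$, for smooth $f$,
\begin{equation}                    \label{product}
\LL \prod_i f(z_i)
= \sum_{i \ne j} \Gamma_f(z_i,z_j) \prod_{l \ne i,j} f(z_l).
\end{equation}

Let $0 < \e < \theta$. Choose a smooth function $\chi$ with $\chi = 0$ on
$(-\infty, \theta - \e]$, $\chi = 1$ on $[\theta,\infty)$ and
$0 \le \chi' \le 2/\e$. For $w \in \Sigma$ put $f_w = \chi(\rho(w,\cdot))$, and let
$$
\Psi(Z) = \int_\Sigma \prod_i f_w(z_i) \, d\mu(w).
$$
This function on $\Sigma^N$ is $\KK$-invariant, so each $R_c$ annihilates it.
Dynkin's formula and \eqref{product} give
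\begin{equation}                    \label{dynkin}
\E \Psi(A_t Z) - \Psi(Z)
= \frac12 \, \E \int_0^t \!\! \int_\Sigma \sum_{i \ne j}
  \Gamma_{f_w}(A_s z_i, A_s z_j) \prod_{l \ne i,j} f_w(A_s z_l) \, d\mu(w) \, ds.
\end{equation}
The function $f_w$ is not smooth everywhere, so this needs a justification.
First replace $d(u,x)$ by $\arccos(r \ip{u}{x})$, $r < 1$, in both factors.
The resulting $f_w$ is smooth and $\Psi$ is still $\KK$-invariant, so
\eqref{dynkin} holds. Only first derivatives of $f_w$ occur in it. They are
bounded uniformly in $r$, and at any given point they converge for almost
every $w$. So we may let $r \to 1$.

It remains to estimate $\Gamma_{f_w}$. Fix $w = (u,v)$ and write
$$
x = u \cos\alpha + \omega \sin\alpha, \qquad y = v \cos\beta + \zeta \sin\beta,
$$
with $0 < \alpha, \beta < \pi$ and unit vectors $\omega \perp u$,
$\zeta \perp v$. Then $\rho(w,z) = \alpha + \beta =: \vartheta$. The gradient
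of $\rho(w,\cdot)$ has components
$$
\xi = -u \sin\alpha + \omega \cos\alpha, \qquad
\eta = -v \sin\beta + \zeta \cos\beta.
$$
Thus $x \wedge \xi = u \wedge \omega$ and $y \wedge \eta = v \wedge \zeta$, while
$$
\xi \otimes y + x \otimes \eta
= (\omega \otimes \zeta - u \otimes v) \sin\vartheta
+ (u \otimes \zeta + \omega \otimes v) \cos\vartheta.
$$
The angles enter only through their sum, which is the reason for our choice of
$\rho$. Put $p = \ip{\omega}{\omega'}$ and $q = \ip{\zeta}{\zeta'}$. By
\eqref{Gamma}, $\Gamma_{f_w}(z,z')$ equals $\chi'(\vartheta) \chi'(\vartheta')$
times
\begin{equation}                    \label{sign}
\begin{aligned}
& (1 + pq) \sin\vartheta \sin\vartheta'
  + (p+q) \cos\vartheta \cos\vartheta' - (p+q) \\
& \qquad = (1-p)(1-q) \sin\vartheta \sin\vartheta'
  - (p+q) (1 - \cos(\vartheta - \vartheta')).
\end{aligned}
\end{equation}
If $\chi'(\vartheta) \chi'(\vartheta') \ne 0$, then $\vartheta$ and $\vartheta'$
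lie in $[\theta-\e,\theta] \subset (0,\pi)$, so \eqref{sign} is at least
$-\e^2$. Hence
$$
\Gamma_{f_w}(z,z') \ge -4 \cdot {\bf 1}_{\{ \theta - \e \le \rho(w,z) \le \theta \}}.
$$
The measure of this set of $w$ does not depend on $z$, and it tends to zero
with $\e$. So the right side of \eqref{dynkin} is at least $-o(1)$ as
$\e \to 0$. In the same limit $\Psi(Z) \to 1 - \mu(Z^\theta)$, and likewise for
$A_t Z$. The lemma follows by bounded convergence.
\endproof

We now let $t \to \infty$. The Lyapunov exponents needed for this are classical
(compare \cite{NRW}), and we include their computation.

\begin{lemma}                       \label{graph}
  Let $Z \subset \Sigma$ be open. Put $\kappa = 1$ if $Z = -Z$, and
  $\kappa = 2$ otherwise. Then for $0 < \theta < \pi$
  $$
  \P \{ (Uy,y) \in Z \text{ for some } y \} \cdot \P \{ d(u,v) \le \theta \}
  \le \kappa \, \mu(Z^\theta).
  $$
\end{lemma}

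\proof
By the Cartan decomposition, $A_t = W' e^{\widehat{\tau}} W''$, where
$W', W'' \in \KK$ and $\tau = \tau(t)$ is diagonal with entries
$\tau_1 \ge \cdots \ge \tau_n \ge 0$. The singular values of $A_t$ are
$e^{\pm \tau_i}$. Let $W$ be Haar distributed in $\KK$ and independent of the
process. Apply Lemma \ref{flow} to $WZ$. Given $A_t$, the element $W'' W$ is
again Haar distributed, so
\begin{equation}                    \label{cartan}
\mu(Z^\theta) \ge \E \, \mu \big( (e^{\widehat{\tau}(t)} W Z)^\theta \big).
\end{equation}

We first show that $\tau_{n-1}(t) \to \infty$ almost surely. Call a $j$-vector
{\em null} if it is the wedge product of vectors $(x_i,y_i)/\sqrt2$, $i \le j$,
where $(x_i)$ and $(y_i)$ are orthonormal systems. These are the unit
$j$-vectors of the subspaces on which $|x|^2 - |y|^2$ vanishes. So $\OO(n,n)$
maps them to multiples of null $j$-vectors. Let $\omega$ be null, and let $P$
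be the orthogonal projection onto its subspace. Expanding the Gram
determinant, we get
$$
\log |e^{s \widehat B} \omega|
= s \, \tr (P \widehat B)
+ s^2 \big[ \tr (P \widehat B^2) - \tr (P \widehat B P)^2 \big] + O(s^3).
$$
The compression $P \widehat B P$ has entries
$\frac12 (\ip{x_i}{B y_l} + \ip{x_l}{B y_i})$. Summing over $B = E_{ab}$ gives
$$
\sum (\tr P \widehat B)^2 = j, \qquad
\sum \tr (P \widehat B^2) = nj, \qquad
\sum \tr (P \widehat B P)^2 = j(j+1)/2.
$$
By It\^o's formula, $\log |A_t \omega|$ is a Brownian motion with variance $j$
per unit time and drift $\sum_{i \le j} (n-i)$.

The maximum of $|A_t \omega|$ over null $j$-vectors is
$e^{\tau_1 + \cdots + \tau_j}$. Up to a factor depending only on $n$, it equals
the maximum over a fixed finite set of null $j$-vectors that spans all the
others. Hence $(\tau_1 + \cdots + \tau_j)/t \to \sum_{i \le j} (n-i)$ almost
surely for each $j$. In particular $\tau_{n-1}/t \to 1$.

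Now fix $W$, and suppose that $Z' = WZ$ contains a point $(q,-q)$. As $Z'$ is
open, we may assume that the last coordinate $q_n$ is nonzero. For some
$\e > 0$, the set $Z'$ contains the normalization of $(p+q, p-q)$ whenever
$p \perp q$ and $|p| \le \e$. We have
$$
e^{\widehat\tau} (p+q, p-q) = (p' + q', p' - q'),
\qquad p' = e^{\tau} p, \quad q' = e^{-\tau} q.
$$
Here $|q'| \le 1$, and $p \mapsto p'$ maps $q^\perp$ onto $(q')^\perp$. The
condition $p \perp q$ implies $\sum_{i<n} p_i^2 \ge q_n^2 |p|^2$. So the vectors
$p'$ fill at least the ball of radius $r = \e |q_n| e^{\tau_{n-1}}$ in
$(q')^\perp$. Let $J$ be the reflection in $(q')^\perp$. It follows that
$e^{\widehat\tau} Z'$ contains $(x,Jx)$ for every unit vector $x$ with
$\ip{x}{q'} \ge |q'|/r$.

Since $r \to \infty$, every point of the half-graph
$$
\Lambda = \{ (x,Jx) : x \in S^{n-1}, \ \ip{x}{q'} \ge 0 \}
$$
lies within distance $o(1)$ of $e^{\widehat\tau} Z'$, uniformly. If $Z = -Z$,
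the same is true of $-\Lambda$. The union $\Lambda \cup (-\Lambda)$ is the graph
of $J$, and its distance from $(u,v)$ is $d(u,Jv)$. The neighborhoods of
$\Lambda$ and $-\Lambda$ have equal measure. Therefore
$$
\liminf_{t \to \infty} \mu \big( (e^{\widehat\tau(t)} W Z)^\theta \big)
\ge \kappa^{-1} \, \P \{ d(u,v) \le \theta \}.
$$
If $W = (W_1,W_2)$, then $WZ$ contains a point $(q,-q)$ exactly when $Z$
contains a point $(Uy,y)$ with $U = -W_1^{-1} W_2$. This $U$ is Haar
distributed. Fatou's lemma in \eqref{cartan} finishes the argument.
\endproof

\noindent {\bf Proof of Theorem \ref{two sets}. }
Apply Lemma \ref{graph} to $Z = (X \times Y)^{s+\e}$. If $d(x,Uy) \le s$ for
some $x \in X$ and $y \in Y$, then $(Uy,y) \in Z$. On the other hand, every
$(u,v) \in Z^\theta$ satisfies $d(u,X) + d(v,Y) < s + \theta + \e$. Now let
$\e \to 0$. The choice $s = 0$, $\theta = \pi/2$ gives \eqref{meet}.
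\endproof

\noindent {\bf Proof of Corollary \ref{bodies}. }
We use the standard concentration inequality \cite[Chapter 5]{L}: a
$1$-Lipschitz function $f$ on $S^{n-1}$, or on the Riemannian product of two
copies of it, satisfies $\P \{ f \ge \E f + t \} \le e^{-(n-1) t^2/2}$.

(i) If $d(u,X) + d(v,Y) \le \pi/2$, then
$$
f(u,v) := \big( (h_X(u)_+)^2 + (h_Y(v)_+)^2 \big)^{1/2} \ge 1.
$$
The function $f$ is $1$-Lipschitz and $\E f \le \sqrt{1-\e} \le 1 - \e/2$.
Now apply \eqref{meet}.

(ii) Let $R$ be the radius in the statement. Put $X = R^{-1} K \cap S^{n-1}$
and $Y = R^{-1} L \cap S^{n-1}$. If the inclusion fails, then
$X \cap UY \ne \emptyset$, so we may assume both sets nonempty. The functions
$(h_X)_+$ and $(h_Y)_+$ are $1$-Lipschitz. Their means are at most $M^*(K)/R$
and $M^*(L)/R$, and these two numbers form a vector of length $1-\e$. So
$f \ge 1$ forces one of the two functions to exceed its mean by $\e/\sqrt2$.
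This has probability at most $2 e^{-\e^2(n-1)/4}$, and \eqref{meet} applies.

(iii) Rescale so that both sections have radius at most $1$. Put
$X = K^\circ \cap S^{n-1}$ and $Y = L^\circ \cap S^{n-1}$. We check that $X$
meets every subspace of codimension $k-1$, using the lifting from \cite{V}.
If $E$ is the subspace of the section, then $P_E K^\circ \supseteq P_E D$.
Lift a finite $\eta$-net of the unit sphere of $E$ to $K^\circ$, interpolate by
a partition of unity, and take the odd part. This gives an odd continuous map
$\phi$ from that sphere to $K^\circ$ with $|P_E \phi(x) - x| \le \eta$. By the
Borsuk--Ulam theorem, every subspace of codimension $k-1$ contains a value of
$\phi$, and hence a point of $K^\circ$ of norm at least $1 - \eta$. Letting
$\eta \to 0$ proves the claim.

By Theorem \ref{subspace}, $d(u,X)$ is stochastically dominated by
$d(u,S^{k-1})$. The latter is the polar angle of the planar vector
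$(|g_k|, |g_{n-k}|)$, formed from independent Gaussian vectors. If this angle
is at least $\arccos \sqrt{k/n} + \e/2$, then the vector is at distance at
least $\sqrt{n} \sin(\e/2)$ from $(\sqrt{k}, \sqrt{n-k})$. Concentration of
the Gaussian norm gives
\begin{equation}                    \label{angle}
\P \{ d(u,X) \ge \arccos \sqrt{k/n} + \e/2 \} \le C e^{-c \e^2 n}.
\end{equation}
The same holds for $Y$ and $l$.

Put $\gamma = (\psi - \e)/2$. Let $X'$ and $Y'$ be the sets of unit vectors at
distance at least $\pi/2 - \gamma$ from $X$ and from $Y$ respectively. Suppose
that the radius of $K \cap UL$ exceeds $1/\sin\gamma$. Then $K \cap UL$ contains
$w/\sin\gamma$ for some unit vector $w$, and by polarity $w \in X' \cap UY'$.
By the triangle inequality $d(u,X') \ge \pi/2 - \gamma - d(u,X)$, and similarly
for $Y'$. So \eqref{meet} gives
$$
\P \{ X' \cap UY' \ne \emptyset \}
\le 2 \, \P \{ d(u,X) + d(v,Y) \ge \pi/2 - 2\gamma \}.
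$$
Since $\pi/2 - 2\gamma = \arccos \sqrt{k/n} + \arccos \sqrt{l/n} + \e$, the
required bound follows from \eqref{angle}.
\endproof

\end{document}
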